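\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,dsfont,hyperref}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\one}{\mathds 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bB}{\mathbb B}
\newcommand{\bP}{\mathbb P}
\newcommand{\sa}{\mathsf a}
\newcommand{\se}{\mathsf e}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fq}{\mathfrak q}
\newcommand{\tw}{\widetilde w_N}
\newcommand{\tH}{\widetilde H}

\title{Dynamics of dipolar Bose gases up to the Gross-Pitaevskii scaling}
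\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ bosons in $\R^3$ with pair potential $N^{3\beta-1}w(N^\beta x)$, where $w$ has a dipolar tail. For every $0<\beta<1$, with no condition on the sign or the size of $w$, we prove that the Bogoliubov dynamics approximates the many-body evolution in norm and that the condensate follows the dipolar Gross-Pitaevskii equation, as long as the solution of the latter does not blow up. We prove the same in the Gross-Pitaevskii scaling $\beta=1$ when the three-body Hamiltonian is coercive. The contact term is then given by the scattering length of the whole potential, tail included. Stability of the $N$-body Hamiltonian is never assumed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Bose-Einstein condensates of strongly magnetic atoms have been produced since 2005 \cite{Gri}; see \cite{Lah} for a review. At large distances, two such atoms interact through
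\[
K_{\rm dip}(x)=\frac{1-3\cos^2\theta_x}{|x|^3},
\]
where $\theta_x$ is the angle between $x$ and the axis of polarization. This kernel takes both signs and is not integrable at infinity. The condensate may therefore be only metastable, since collapsed states can have a much lower energy. One still expects the Gross-Pitaevskii (GP) equation to describe the gas until its solution becomes singular.

The derivation of this equation is usually studied for potentials $N^{3\beta-1}w(N^\beta x)$ with $0<\beta\le1$, the physical scaling being $\beta=1$. For $w\ge0$ of short range, the whole interval is understood. The GP equation was derived by Erd\H os, Schlein and Yau \cite{ESY}, and a rate of convergence was obtained in \cite{BOS}. The norm approximation of the wave function is due to Lewin, Nam and Schlein \cite{LNS} for $\beta=0$, to Brennecke, Nam, Napi\'orkowski and Schlein \cite{BNNS} for $\beta<1$, and to Caraci, Oldenburg and Schlein \cite{COS} for $\beta=1$.

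Much less is known when $w$ has an attractive part. For compactly supported potentials, Pickl \cite{Pic} proved condensation for $\beta<1/6$, and Chong \cite{Cho} obtained a norm approximation around coherent states for $\beta<1/2$. Jeblick and Pickl \cite{JP} reached $\beta=1$ for a class of stable short-range potentials with a small negative part. In two dimensions, the range is $\beta<3/2$ without stability \cite{BDN} and all $\beta$ with stability \cite{Rei}; see also \cite{NN}. For dipolar gases, the closest result is that of Triay \cite{Tri19}. He proved the norm approximation for $\beta<1/6$ and the convergence of the density matrix for $\beta<1/4$. When $\widehat w$ is non-negative and integrable, these thresholds become $1/5$ and $3/8$. We know of no derivation with a dipolar tail at $\beta=1$. The corresponding ground state problem is listed as open in \cite{RT}, and \cite{Tri18} contains partial results.

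In this paper we prove both statements for all $\beta<1$, for the potentials considered in \cite{Tri19} and with no condition on $\widehat w$. We also prove them for $\beta=1$ under a condition which involves only three particles. This condition allows $N$-body Hamiltonians that are not stable of the second kind.

The proof uses nothing about the exact evolution except its unitarity. We construct an approximate solution whose error in the Schr\"odinger equation is small in $L^2$, and we apply Duhamel's formula. This was done for small $\beta$ in \cite{BPPS}, and the idea of avoiding a priori bounds on the exact solution is also central in \cite{BDN}. We factor out the condensate and the pair correlations by Weyl and Bogoliubov transformations, following \cite{RS,GMM,BOS}. The singular terms that remain are removed by five correctors, which are defined through the resolvent of a Hamiltonian with at most $N^\varepsilon$ particles. (A resolvent describes correlations in the static problem in \cite{BBCO}.) For $\beta<1$ this Hamiltonian is coercive, an observation already behind the localization method of \cite{NN,Tri19}. For $\beta=1$ it need not be. We then switch off the attraction whenever four particles are close together, and we show by an Agmon estimate that this costs only a small error.

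\section{Setting and main result}

\subsection{The effective equation}

Throughout the paper,
\begin{equation}\label{eq:w}
w=w_0+b\,\one_{|x|>R}K,\qquad K(x)=\frac{\Omega(x/|x|)}{|x|^3},
\end{equation}
where $b\in\R$, $R>0$, the functions $w_0\in L^1(\R^3)\cap L^2(\R^3)$ and $\Omega\in L^2(\mathbb S^2)$ are real and even, and $\int_{\mathbb S^2}\Omega=0$. Then $w\in L^p$ for $1<p\le2$. With $\widehat v(p)=\int v(x)e^{-ip\cdot x}\dd x$, the functions $\widehat K$ and $\widehat w$ are bounded \cite[Chapter 4]{Duo}, and the cancellation of $\Omega$ gives $|\widehat{\one_{|x|\le R}K}(p)|\le C|p|^2$. We set
\[
w_N(x)=N^{3\beta}w(N^\beta x),\qquad \nu=N-1,\qquad V=w_N/\nu,\qquad \lambda=N^\beta/\nu .
\]
Thus $V(x)=\lambda N^{2\beta}w(N^\beta x)$, and $\lambda$ tends to $\lambda_\infty=0$ if $\beta<1$ and to $\lambda_\infty=1$ if $\beta=1$.

When $\beta=1$, and only then, we assume that $|w(x)|\le C(1+|x|)^{-3}$ and that, for some $0<\delta\le 1$,
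\begin{equation}\label{eq:S}
\sum_{j=1}^3-\Delta_{x_j}+\sum_{1\le i<j\le3}w(x_i-x_j)\ \ge\ \delta\sum_{j=1}^3-\Delta_{x_j}\qquad\text{on }L^2(\R^9).
\end{equation}
Spreading the third particle over a large region gives the same inequality for two particles, and hence $-2\Delta+w\ge-2\delta\Delta$. Since $|w|\le C(-\Delta)$, these inequalities hold for $\lambda w$, with $\delta/2$, when $N$ is large.

For any $0<\beta\le 1$ and large $N$, the form $-2\Delta+\lambda w$ is therefore coercive on $\dot H^1(\R^3)$. As $w\in L^{6/5}\subset\dot H^{-1}$, the scattering equation
\[
(-2\Delta+\lambda w)\,\omega_\lambda=\lambda w
\]
has a unique solution in $\dot H^1$, which is real and even. We define
\[
\omega(x)=\omega_\lambda(N^\beta x),\qquad f=1-\omega,\qquad \tw=w_Nf,\qquad g=\int_{\R^3}w_0-\int_{\R^3}w\,\omega_{\lambda_\infty},
\]
so that $-2\Delta\omega=Vf$. For $\beta<1$ we have $g=\int w_0$. For $\beta=1$, the number $g/8\pi$ is the scattering length of $w$. It depends on $b$, as predicted in the physics literature \cite{YY}. The dipolar GP equation and its $N$-dependent version are
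\begin{align}
i\partial_t\varphi&=\big(-\Delta+g|\varphi|^2+bK*|\varphi|^2\big)\varphi,&\varphi(0)&=u_0,\label{eq:GP}\\
i\partial_tu_N&=\big(-\Delta+\tw*|u_N|^2\big)u_N,&u_N(0)&=u_0.\label{eq:GPN}
\end{align}
We omit the chemical potential, which only changes phases. We fix a normalized $u_0\in H^4(\R^3)$, the maximal solution $\varphi\in C([0,T_*),H^4)$ of \eqref{eq:GP}, and a time $T<T_*$. Both global existence and blow-up can occur \cite{CMS}.

\begin{prop}\label{prop:GP}
For $N$ large, $\|\omega\|_{L^\infty}+\|\widehat{\tw}\|_{L^\infty}\le C$, the solution $u_N$ exists on $[0,T]$, and
\[
\|u_N(t)\|_{H^4}+\|\partial_tu_N(t)\|_{H^2}\le C .
\]
Moreover $u_N\to\varphi$ in $C([0,T],H^2)$. If $|x|^{1/4}w_0\in L^1$, the difference is $O(N^{-\beta/4}+|\lambda-\lambda_\infty|)$.
\end{prop}

\begin{proof}
Coercivity gives $\|\omega_\lambda\|_{L^6}\le C$ and $\|\omega_\lambda-\omega_{\lambda_\infty}\|_{L^6}\le C|\lambda-\lambda_\infty|$. We have $\omega_\lambda=\lambda(8\pi|x|)^{-1}*(w-w\omega_\lambda)$. The Hardy-Littlewood-Sobolev inequality bounds $\omega_\lambda$ in $L^{14}$. Hence $w\omega_\lambda$ is bounded in $L^1\cap L^{7/4}$, and $\omega_\lambda$ is bounded in $L^\infty$. Next,
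\[
\widehat{\tw}(p)=b\widehat K(p)+\big(\widehat{w_0}-\widehat{w\omega_\lambda}-b\,\widehat{\one_{|x|\le R}K}\big)(N^{-\beta}p)
\]
is uniformly bounded and converges pointwise to $g+b\widehat K(p)$. Under the moment condition, the difference is at most $C(N^{-\beta}|p|)^{1/4}+C|\lambda-\lambda_\infty|$. For $\beta=1$ this uses $|x|^{1/4}w\in L^{6/5}$.

The nonlinearity satisfies
\[
\|(v*|u|^2)u\|_{H^s}\le C\|\widehat v\|_{L^\infty}\|u\|_{H^2}^2\|u\|_{H^s},\qquad s=2,4,
\]
and it is locally Lipschitz on $H^2$, uniformly in $N$. By dominated convergence, $\varphi$ solves \eqref{eq:GPN} up to an error tending to zero in $C([0,T],H^2)$, at the stated rate under the moment condition. Gr\"onwall's lemma and a continuity argument give existence and convergence in $H^2$. The estimate with $s=4$ then gives the remaining bounds.
\end{proof}

\subsection{Main result: condensation and norm approximation}

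Let $\Psi_N(t)=e^{-itH_N}\Psi_N(0)$, where $\Psi_N(0)\in L^2(\R^3)^{\otimes_sN}$ is normalized and
\[
H_N=\sum_{j=1}^N-\Delta_{x_j}+\frac1{N-1}\sum_{i<j}w_N(x_i-x_j).
\]
We denote by $\Gamma^{(1)}_{\Psi}$ the one-body density matrix of $\Psi$, with trace one. Let $\cF$ be the bosonic Fock space over $L^2(\R^3)$, with number operator $\cN$ and kinetic energy $\cK=\dG(-\Delta)$. Let $Q(t)=1-|u_N(t)\rangle\langle u_N(t)|$, and let $\cF_+(t)\subset\cF$ be the Fock space over the range of $Q(t)$. The excitation map of \cite{LNSS} is the isometry
\[
U_N(t):\ \sum_{n=0}^N\frac{a^*(u_N(t))^{N-n}}{\sqrt{(N-n)!}}\,\Phi^{(n)}\ \longmapsto\ \bigoplus_{n=0}^N\Phi^{(n)}\in\cF_+(t).
\]
For a symmetric kernel $J$ we write $\bP(J)=\frac12\iint J(x,y)a_x^*a_y^*\,\dd x\,\dd y+{\rm h.c.}$ With $h=-\Delta+\tw*|u_N|^2$ and
\[
K_1(x,y)=u_N(x)\tw(x-y)\overline{u_N(y)},\qquad K_2(x,y)=u_N(x)\tw(x-y)u_N(y),
\]
the Bogoliubov equation reads
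\begin{equation}\label{eq:Bog}
i\partial_t\Phi=\mathbb H(t)\Phi,\qquad \Phi(0)=U_N(0)\Psi_N(0),\qquad \mathbb H=\dG(h+QK_1Q)+\bP(Q\otimes Q\,K_2).
\end{equation}
It defines a unitary flow which maps $\cF_+(0)$ onto $\cF_+(t)$ \cite{LNS}.

\begin{theo}[Main Theorem]\label{theo}
Let $0<\beta\le1$ and let $w$ be as in \eqref{eq:w}. If $\beta=1$, assume also $|w(x)|\le C(1+|x|)^{-3}$ and \eqref{eq:S}. Let $u_0\in H^4$ and $T<T_*$ be as above. Suppose that, for some $0<\sigma\le1/4$,
\begin{equation}\label{eq:init}
\tr\Big((1-\Delta)^{\sigma/2}Q(0)\Gamma^{(1)}_{\Psi_N(0)}Q(0)(1-\Delta)^{\sigma/2}\Big)\le C_0N^{-1}.
\end{equation}
Set $\alpha=c_0\sigma(1-\beta)$ if $\beta<1$ and $\alpha=c_0\sigma$ if $\beta=1$, where $c_0>0$ is a numerical constant. Then the following holds for $N$ large and $0\le t\le T$, with $C$ depending only on $w,\beta,\sigma,u_0,T,C_0$.
\begin{enumerate}
\item There is a real phase $\vartheta_N(t)$, independent of $\Psi_N(0)$, such that
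\[
\big\|U_N(t)\Psi_N(t)-e^{i\vartheta_N(t)}\Phi(t)\big\|\le CN^{-\alpha}.
\]
\item We have
\[
\big\|\Gamma^{(1)}_{\Psi_N(t)}-|u_N(t)\rangle\langle u_N(t)|\big\|_{\mathfrak S_1}\le CN^{-\alpha}.
\]
In particular $\Gamma^{(1)}_{\Psi_N(t)}\to|\varphi(t)\rangle\langle\varphi(t)|$ in trace norm, uniformly on $[0,T]$.
\item If $\beta<1/2$, both statements remain true with $w_N$ in place of $\tw$ in \eqref{eq:GPN} and \eqref{eq:Bog}, and with $\alpha=c_0\sigma(1-2\beta)$.
\end{enumerate}
\end{theo}

\begin{rem}
The effective dynamics in (3) is, up to phases, the one used in \cite{Tri19}. The proofs there use \eqref{eq:init} with $\sigma=1$, which is a stronger assumption than ours. The product state $u_0^{\otimes N}$ satisfies \eqref{eq:init}. For such uncorrelated data at $\beta=1$, the existence of a rate in the norm approximation was left open in \cite{COS}, even for $w\ge0$.
\end{rem}

\begin{rem}
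Since $\sum_{j\le 3}|p_j|^2\ge\frac13\sum_{i<j\le 3}|p_i-p_j|^2$, condition \eqref{eq:S} holds as soon as $-c\Delta+w\ge0$ for some $c<4/3$. By Hardy's inequality, this is the case for any $w_0\ge0$ if $|b|\,\|\Omega\|_{L^\infty}<R/3$. One example is $w_0=0$, $K=K_{\rm dip}$ and $0<b<R/6$. There the GP energy is unbounded from below, so $H_N$ is not stable of the second kind.
\end{rem}

\begin{rem}
Two questions remain open. First, our exponent $\alpha$ is small and we do not claim that it is optimal; for small $\beta$, those of \cite{Tri19} are better. Second, \eqref{eq:S} rules out bound states of two or three particles, although not of larger clusters. We do not know whether it can be weakened to a non-resonance condition.
\end{rem}

\section{The corrector method}

\subsection{Presentation of the method}

We write $u=u_N(t)$. Let $\Lambda=N^\varepsilon$, where $\varepsilon=\varepsilon_0(1-\beta)$ if $\beta<1$ and $\varepsilon=\varepsilon_0$ if $\beta=1$. The small numerical constant $\varepsilon_0$ is fixed at the end. The notation
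\[
X\lesssim Y\qquad\text{means}\qquad X\le C\Lambda^cY,
\]
where $c$ is a numerical constant, independent of $\varepsilon$, and $C$ is as in Theorem \ref{theo}. All bounds are uniform in $t\in[0,T]$. On $\cF$ and on $L^2(\R^{3n})$, the $H^{\pm1}$ norm is $\|(\cK+1)^{\pm1/2}\cdot\|$.

We have $\|V\|_{L^p}=\nu^{-1}N^{3\beta(1-1/p)}\|w\|_{L^p}$. Taking $p=3/2$, $p=6/5$ and $p$ close to $1$, the H\"older and Sobolev inequalities give
\begin{gather}
|V|\le C\lambda(-\Delta),\qquad |V|\le CN^{-1/2}(-\Delta)^{5/4},\qquad |V|\lesssim N^{-1}(1-\Delta)^2,\label{eq:V}\\
\big\||V|*m^2\big\|_{L^\infty}\lesssim N^{-1}\|m\|_{L^2\cap L^\infty}^2.\label{eq:Vm}
\end{gather}
The inequalities \eqref{eq:V} also hold for $V(x-y)$, with $\Delta$ acting on $x$ only.

We describe pair interactions by the map $\sa\xi(x,y)=2^{-1/2}a_xa_y\xi$, with values in $L^2(\R^6,\cF)$. On that space, $V$, $f$ and $\omega$ act by multiplication in the variable $x-y$. Let $F\in L^2(\R^6,\cF)$ be symmetric in $(x,y)$. Its component with $n-2$ particles is a function of $n$ variables, which we call $F_{ij}$ when $(x,y)$ is placed at $(x_i,x_j)$. In the $n$-particle sector,
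\begin{equation}\label{eq:a}
(\sa\xi)_{12}=\tbinom n2^{1/2}\xi,\qquad \sa^*F=\tbinom n2^{-1/2}\sum_{i<j}F_{ij},\qquad \sa^*V\sa=\sum_{i<j}V_{ij},
\end{equation}
where $V_{ij}=V(x_i-x_j)$. So $H_N$ is the restriction of $\mathcal H=\cK+\sa^*V\sa$ to the $N$-particle sector.

The condensate and the pair correlations are generated by $\mathcal W=e^{\sqrt\nu(a^*(u)-a(u))}$ and $e^B$, where
\[
B=\frac12\iint k(x,y)a_x^*a_y^*\,\dd x\,\dd y-{\rm h.c.},\qquad k=-(1-\Delta_x-\Delta_y)^{-1}K_2 .
\]
Recall that $e^{-B}a_xe^B=a_x+d_x$, with
\[
d_x=\int\big(\fp(x,z)a_z+\fs(x,z)a_z^*\big)\dd z,\qquad \fp=\sum_{l\ge1}\frac{(k\bar k)^l}{(2l)!},\qquad \fs=\sum_{l\ge0}\frac{(k\bar k)^lk}{(2l+1)!}.
\]
Here products of kernels are operator products. We also set $\fq=\fs-k+\fp\fs$ and $\tilde k(x,y)=k(x,y)+\nu\omega(x-y)u(x)u(y)$.

\begin{lem}\label{lem:kernels}
The kernels $k,\fp,\fs$ are bounded in $H^{2/5}(\R^6)$, and $\tilde k$ is bounded in $H^{5/4}(\R^6)$. There is a function $m$, bounded in $L^2\cap L^\infty$, such that
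\[
|u(x)|+\|\fp(x,\cdot)\|_{H^{2/5}}+\|\fs(x,\cdot)\|_{H^{2/5}}\le m(x),\qquad|\fq(x,y)|\le m(x)m(y).
\]
The time derivatives of these kernels and of $u$ obey the same bounds.
\end{lem}

\begin{proof}
Since $\widehat{\tw}$ is bounded,
\[
|\widehat k(p_1,p_2)|\le C\,\frac{v(p_1+p_2)}{1+|p_1|^2+|p_2|^2},\qquad v=|\widehat u|*|\widehat u|\in L^1\cap L^2 .
\]
As $(1+|p|^2)^{-4/5}\in L^2(\R^3)$, we get $\|k\|_{H^{2/5}}\le C\|v\|_{L^2}$ and $\sup_x\|k(x,\cdot)\|_{H^{2/5}}\le C\|v\|_{L^1}$. The bounds on $\fp,\fs,\fq$ follow by summing the series. For $\fq$, note that each term has at least three factors, so that it is bounded pointwise by the Cauchy-Schwarz inequality.

Let $\phi=\nu\omega$. Then $\widehat\phi=\widehat{\tw}/(2|p|^2)$, and separating high and low frequencies gives
\begin{equation}\label{eq:phi}
\phi=\phi_1+\phi_2,\qquad\|\phi_1\|_{H^{1/4}}+\|\phi_2\|_{W^{1,\infty}}\le C.
\end{equation}
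Functions in $H^2(\R^3)$ are bounded and $1/2$-H\"older, so they are multipliers on $H^{1/4}$. Hence
\[
\|\phi(x-y)v_1(x)v_2(y)\|_{H^s(\R^6)}\le C\|v_1\|_{H^s}\|v_2\|_{H^2},\qquad s=0,\tfrac14 .
\]
With derivatives on $\R^6$ and $\phi=\phi(x-y)$, the scattering equation gives
\[
(1-\Delta)\tilde k=\phi\,(1+\Delta)(u\otimes u)-2\dv\big(\phi\nabla(u\otimes u)\big),
\]
which is therefore bounded in $H^{-3/4}$. These arguments only use the $H^2$ norm of each factor $u$, so they apply to the time derivatives as well.
\end{proof}

We define $\se=\se_1+\se_2$, where
\begin{align*}
\se_1\xi(x,y)&=\sqrt{\nu/2}\,\big(u(x)(a_y+d_y)+u(y)(a_x+d_x)\big)\xi,\\
\se_2\xi(x,y)&=2^{-1/2}\big(d_xa_y+d_ya_x+{:}d_xd_y{:}+\fq(x,y)+\tilde k(x,y)\big)\xi,
\end{align*}
and the colons denote normal ordering. We have $\|d_x\xi\|\le Cm(x)\|(\cN+1)^{1/2}\xi\|$. By \eqref{eq:Vm} and Lemma \ref{lem:kernels}, every $\xi$ with at most $2\Lambda$ particles satisfies
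\begin{equation}\label{eq:e}
\||V|^{1/2}\se_1\xi\|\lesssim\|\xi\|,\qquad\||V|^{1/2}\se_2\xi\|\lesssim N^{-1/4}\|\xi\|,\qquad\|V\se\xi\|\lesssim N^2\|\xi\|.
\end{equation}
In the second bound, the term $\tilde k$ is estimated by the second inequality in \eqref{eq:V}, and all other terms are $\lesssim N^{-1/2}\|\xi\|$. The third bound follows from $\|V\|_{L^2}\le CN^{1/2}$, $\|k\|_{H^2}\le CN^{3/2}$ and $|\nu\omega|\le CN$. The first two bounds also hold for $\partial_t\se_1$ and $\partial_t\se_2$.

We also need the Bogoliubov Hamiltonian without projections, $\mathbb L=\dG(h+K_1)+\bP(K_2)$. We write $\equiv$ for equality up to a real function of $t$. Algebraic identities are understood on vectors with $\cN^j(\cK+1)\xi\in\cF$ for all $j$. For fixed $N$, this space is preserved by $\mathcal W$ and $e^B$, because $u$ and $k$ are in $H^2$.

\begin{lem}\label{lem:gen}
Let $\bB(t)$ be such that $\cK+\bB\equiv e^{-B}\mathbb Le^B-ie^{-B}\partial_te^B$. There is a real function $\vartheta$ with $\vartheta(0)=0$ such that $\mathcal U=e^{i\vartheta}\mathcal We^B$ satisfies $(i\partial_t-\mathcal H)\,\mathcal U=\mathcal U\,(i\partial_t-\cG)$, where
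\begin{equation}\label{eq:G}
\cG=\cK+\bB+(\sa+\se)^*V(\sa+\se)-\se_1^*Vf\se_1 .
\end{equation}
\end{lem}

\begin{proof}
We have $\mathcal W^*a_x\mathcal W=a_x+\sqrt\nu\,u(x)$. With $v=(\tw*|u|^2)u$, equation \eqref{eq:GPN} gives
\[
\mathcal W^*\cK\mathcal W-i\mathcal W^*\partial_t\mathcal W\equiv\cK-\sqrt\nu\,(a^*(v)+a(v)).
\]
The interaction becomes $\frac12\iint V(Z+E+D)^*(Z+E+D)$, where
\[
Z=\nu f(x-y)u(x)u(y),\quad E=\sqrt\nu\,(u(x)a_y+u(y)a_x),\quad D=a_xa_y+\nu\omega(x-y)u(x)u(y).
\]
Since $VZ=K_2$, the terms containing $Z$ add up to $\sqrt\nu\,(a^*(v)+a(v))+\bP(K_2)$ and a scalar. So the linear terms cancel. Moreover $\frac12\iint VfE^*E=\dG(\tw*|u|^2+K_1)$. Thus
\[
\mathcal W^*\mathcal H\mathcal W-i\mathcal W^*\partial_t\mathcal W\equiv\mathbb L+\frac12\iint V(E+D)^*(E+D)-\frac12\iint VfE^*E .
\]
The contraction of $(a_x+d_x)(a_y+d_y)$ is $(k+\fq)(x,y)$. Conjugation by $e^B$ therefore turns $E/\sqrt2$ into $\se_1$ and $D/\sqrt2$ into $\sa+\se_2$. The scalars are absorbed in $\vartheta$.
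\end{proof}

We will truncate a solution of the quadratic equation generated by $\cK+\bB$, correct it into an approximate solution for $\cG$, and project the result onto the $N$-particle sector.

\subsection{Estimates on the Bogoliubov dynamics}

Let $\cQ$ be the real vector space of operators $\dG(A)+\bP(J)$, with $A$ self-adjoint and $J$ symmetric, normed by
\[
\|A\|_{L^2\to L^2}+\|A\|_{H^\sigma\to H^\sigma}+\|J\|_{H^\sigma(\R^6)}.
\]
We set $\mathcal M=1+\dG((1-\Delta)^\sigma)$ and $\|\xi\|_j=\|(\cN+1)^j\mathcal M^{1/2}\xi\|$.

\begin{prop}\label{prop:Bog}
The operator $\bB(t)$ can be chosen in $\cQ$, continuous in $t$ and bounded uniformly in $N$. For every integer $j\ge0$,
\[
\|(\cN+1)^j\bB\xi\|\le C_j\|(\cN+1)^{j+1}\xi\|,\qquad\|\bB\xi\|_j\le C_j\|\xi\|_{j+1}.
\]
The operators $e^{\pm B}$ and the flow of $\cK+\bB(t)$ are bounded, uniformly in $N$, for the norms $\|(\cN+1)^j\cdot\|$ and $\|\cdot\|_j$.
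\end{prop}

\begin{proof}
We have
\begin{equation}\label{eq:comm}
[\dG(A),B]=\bP\big((A\otimes1+1\otimes A)k\big),\qquad[\bP(J),B]\equiv\dG(k\bar J+J\bar k).
\end{equation}
So $[\,\cdot\,,B]$ is a bounded map on $\cQ$ modulo scalars, and the same is true of conjugation by $e^{sB}$ for $|s|\le1$. This takes care of $\dG(\tw*|u|^2+K_1)$ and of $ie^{-B}\partial_te^B=\int_0^1e^{-sB}(i\partial_tB)e^{sB}\dd s$.

The kernel $K_2$ is not bounded in $L^2(\R^6)$, but it defines a uniformly bounded operator on $L^2$ and on $H^\sigma$. Hence $[\bP(K_2),B]$ is bounded in $\cQ$ modulo scalars. The definition of $k$ gives $[\cK,B]+\bP(K_2)=-\bP(k)$. Differentiating $e^{-sB}(\cK+s\bP(K_2))e^{sB}$ in $s$, we find
\[
e^{-B}(\cK+\bP(K_2))e^B=\cK+\int_0^1e^{-sB}\big(-\bP(k)+s[\bP(K_2),B]\big)e^{sB}\dd s .
\]
This proves the first claim.

Let $\mathbb Q=\dG(A)+\bP(J)$ be bounded in $\cQ$; both $\bB$ and $iB$ are of this form. It is bounded by $\cN+1$ and changes $\cN$ by at most two. Hence $\pm i[\mathbb Q,(\cN+1)^{2j}]\le C_j(\cN+1)^{2j}$, and Gr\"onwall's lemma propagates the moments of $\cN$.

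Next let $\xi_x=(1-\Delta_x)^{\sigma/2}a_x\xi$. Then $\|\xi\|_j^2$ is equivalent to $\|(\cN+1)^j\xi\|^2+\int\|(\cN+1)^j\xi_x\|^2\dd x$. We have $(\mathbb Q\xi)_x=\mathbb Q\xi_x+\mathcal R_x$, where
\[
\mathcal R_x=(1-\Delta_x)^{\sigma/2}\int\big(A(x,z)a_z+J(x,z)a_z^*\big)\xi\,\dd z,\qquad\int\|(\cN+1)^j\mathcal R_x\|^2\dd x\le C_j\|\xi\|_j^2 .
\]
This gives the bound on $\|\bB\xi\|_j$. If $\xi$ evolves under $\cK+\mathbb Q$, then $\xi_x$ evolves under $\cK-\Delta_x+\mathbb Q$ with source $\mathcal R_x$. Duhamel's formula, the moment bounds and Gr\"onwall's lemma then control $\|\xi\|_j$. Omitting the kinetic terms gives the result for $e^{\pm B}$.
\end{proof}

\subsection{Estimate on the remainder}

Let $P=\one(\dG(1-\Delta)\le\Lambda)$. The main step of the proof is the following.

\begin{prop}[Correctors]\label{prop:corr}
Let $\eta\in C^1([0,T],\cF)$ satisfy $\eta=P\eta$ and $\|\eta\|+\|\partial_t\eta\|\lesssim1$. There exists $\zeta\in C^1([0,T],\cF)\cap C([0,T],D(\cK))$, with at most $\Lambda+20$ particles, such that
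\[
\|\zeta\|\lesssim N^{-1/2},\qquad\big\|(i\partial_t-\cG)(\eta+\zeta)-(i\partial_t-\cK-\bB)\eta\big\|\lesssim N^{-1/5}.
\]
\end{prop}

In this subsection all sectors have $n\le2\Lambda$ particles, so that powers of $n$ are absorbed in $\lesssim$. If $\beta<1$, set $\cZ=0$. If $\beta=1$, let $r=\Lambda^9/N$ and
\[
\cZ=\theta\sum_{i<j}(V_{ij})_-,\qquad V_-=\max(-V,0),
\]
where $\theta$ is the indicator function of the configurations in which some four particles have all their mutual distances at most $6r$. In both cases, we define on all of $L^2(\R^{3n})$
\[
\tH=\cK+\sum_{i<j}V_{ij}+\cZ,\qquad G=(\tH+1)^{-1}.
\]
The potential in $\tH$ is bounded in absolute value by $\mathcal A=\sum_{i<j}|V_{ij}|$. For $\beta=1$ and $S\subset\{1,\dots,n\}$ we use the weight
\[
\rho_S=\Big(r^2+\sum_{i\in S}|x_i-\bar x_S|^2\Big)^{1/2},\qquad\bar x_S=\frac1{|S|}\sum_{i\in S}x_i .
\]
It increases with $S$, and it satisfies $|\nabla\rho_S|\le1$ and $\rho_S\ge|x_i-x_j|/\sqrt2$ for $i,j\in S$.

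The correctors are
\[
\zeta_1=-G\sa^*V(\sa+\se)\eta,\qquad\zeta_{j+1}=-G\sa^*V\se\zeta_j\quad(1\le j\le4).
\]
We put $\zeta=\sum_{j=1}^5\zeta_j$ and $\xi=\eta+\zeta$. Each step adds at most four particles. Proposition \ref{prop:corr} rests on three lemmas, whose proofs we give afterwards.

\begin{lem}[Coercivity]\label{lem:coer}
For $N$ large, $\tH\ge C^{-1}\cK$. If $\beta=1$ and $|S|\ge3$, then also $\rho_S^{-2}\le\frac13\tH$. Moreover,
\begin{equation}\label{eq:res}
\|G\sa^*VF\|_{H^1}+N^{1/2}\|G\sa^*VF\|\lesssim\||V|^{1/2}F\|.
\end{equation}
\end{lem}

\begin{lem}[Short-distance behavior]\label{lem:short}
We have $\||V|^{1/2}(\sa\xi+\omega\se_1\xi)\|\lesssim N^{-1/5}$.
\end{lem}

\begin{lem}[Clusters of four particles]\label{lem:cluster}
We have $\|\cZ\zeta\|\lesssim N^{-1/4}$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:corr}]
Since $\eta=P\eta$, every Sobolev norm of $\eta$ and $\partial_t\eta$ of fixed order is $\lesssim1$. By \eqref{eq:V}, the vectors $|V|^{1/2}\sa\eta$ and $|V|^{1/2}\sa\partial_t\eta$ have norm $\lesssim N^{-1/2}$. The operator $G$ does not depend on time, so \eqref{eq:e} and \eqref{eq:res} give
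\begin{equation}\label{eq:zeta}
\|\zeta_j\|+\|\partial_t\zeta_j\|\lesssim N^{-j/2},\qquad\|\zeta_j\|_{H^1}\lesssim N^{-(j-1)/2}.
\end{equation}
For fixed $N$, the sources are continuous in $t$ with values in $\cF$, and $D(\tH)=H^2$. Hence $\zeta$ has the stated regularity.

By construction, $(\tH+1)\zeta=-\sa^*V(\sa\eta+\se\xi-\se\zeta_5)$. Inserting this in \eqref{eq:G} and using $1-f=\omega$, we obtain
\begin{align*}
(\cG-i\partial_t)\xi-(\cK+\bB-i\partial_t)\eta={}&(\bB-1-i\partial_t)\zeta+\sa^*V\se\zeta_5\\
&+\se_1^*V\se_2\xi+\se_2^*V(\sa+\se)\xi\\
&+\se_1^*V(\sa\xi+\omega\se_1\xi)-\cZ\zeta .
\end{align*}
The first line is $\lesssim N^{-1/2}$ by \eqref{eq:zeta} and the last bound in \eqref{eq:e}. The second line is $\lesssim N^{-1/4}$ by \eqref{eq:e}, because $\||V|^{1/2}\sa\xi\|\lesssim\|\xi\|_{H^1}\lesssim1$. The third line is $\lesssim N^{-1/5}$ by Lemmas \ref{lem:short} and \ref{lem:cluster}.
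\end{proof}

\subsubsection{Coercivity: proof of Lemma \ref{lem:coer}}

By \eqref{eq:V}, $\mathcal A\le C\lambda n\cK$. If $\beta<1$, then $\lambda\Lambda\to0$ and $\tH\ge\cK/2$. We assume $\beta=1$ in the first two steps.

\medskip\noindent\textbf{Step 1: Decomposition into clusters.}
Choose smooth functions $\chi_0,\chi_1$ on $\R^3$, radial, with $\chi_0^2+\chi_1^2=1$, $\chi_1=1$ for $|x|\le1$ and $\chi_1=0$ for $|x|\ge2$. For a graph $\mathfrak g$ on $\{1,\dots,n\}$, let
\[
\chi_{\mathfrak g}=\prod_{\{i,j\}\in\mathfrak g}\chi_1\Big(\frac{x_i-x_j}r\Big)\prod_{\{i,j\}\notin\mathfrak g}\chi_0\Big(\frac{x_i-x_j}r\Big).
\]
Then $\sum_{\mathfrak g}\chi_{\mathfrak g}^2=1$ and $\sum_{\mathfrak g}|\nabla\chi_{\mathfrak g}|^2\le Cn^2r^{-2}$.

If $\mathfrak g$ has a component with at least four vertices, it has a connected subgraph with exactly four. On the support of $\chi_{\mathfrak g}$ we then have $\theta=1$, so the potential in $\tH$ is non-negative. Otherwise we drop $\cZ\ge0$ and apply the rescaled form of \eqref{eq:S}, or its two-body consequence, to each component. Particles in different components are at distance at least $r$, where $|V|\le Cr^{-2}$. The IMS localization formula now yields
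\begin{equation}\label{eq:IMS}
\tH\ge\tfrac\delta2\cK-Cn^2r^{-2}.
\end{equation}

\medskip\noindent\textbf{Step 2: Low and high momenta.}
We treat low momenta separately, as in the generalized Dyson lemma of \cite{LSS}. Let $\kappa=N\Lambda^{-7}$, so that $r\kappa=\Lambda^2$. Write $\psi=\psi'+\psi''$ with $\psi'=\one(\cK\le\kappa^2)\psi$. By \eqref{eq:V},
\[
\|\mathcal A^{1/2}\psi'\|^2\le Cn^2(\kappa/N)^{1/2}\|\nabla\psi'\|^2\le C\Lambda^{-3/2}\|\nabla\psi'\|^2,\qquad\|\mathcal A^{1/2}\psi''\|^2\le C\Lambda\|\nabla\psi''\|^2 .
\]
So the cross term in $\langle\psi,\tH\psi\rangle$ is at most $C\Lambda^{-1/4}\|\nabla\psi'\|\|\nabla\psi''\|$. We apply \eqref{eq:IMS} to $\psi''$, for which $n^2r^{-2}\|\psi''\|^2\le C\Lambda^{-2}\|\nabla\psi''\|^2$. This gives
\[
\langle\psi,\tH\psi\rangle\ge(1-o(1))\|\nabla\psi'\|^2+\tfrac\delta3\|\nabla\psi''\|^2 .
\]
In particular $\tH\ge C^{-1}\cK$. Hardy's inequality in dimension $3(|S|-1)\ge6$ and the bound $\rho_S\ge r$ give
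\[
\|\rho_S^{-1}\psi\|\le\tfrac12\|\nabla\psi'\|+\Lambda^{-2}\|\nabla\psi''\|.
\]
For large $N$, the last two inequalities imply $\rho_S^{-2}\le\frac13\tH$.

\medskip\noindent\textbf{Step 3: The resolvent.}
For all $\beta\le1$, we now know that $G$ is uniformly bounded from $H^{-1}$ to $H^1$. This gives the $H^1$ bound in \eqref{eq:res}, and also $\|\mathcal A^{1/2}G\mathcal A^{1/2}\|\lesssim1$. Let $G_0=(\cK+1)^{-1}$. By \eqref{eq:V}, $\|\mathcal A^{1/2}G_0\|\lesssim N^{-1/2}$. The resolvent identity gives
\[
\|\mathcal A^{1/2}G\|\le\big(1+\|\mathcal A^{1/2}G\mathcal A^{1/2}\|\big)\|\mathcal A^{1/2}G_0\|\lesssim N^{-1/2}.
\]
As $\sa^*|V|\sa=\mathcal A$, taking adjoints proves the $L^2$ bound.\qed

\subsubsection{Short-distance behavior: proof of Lemma \ref{lem:short}}

We show that $\zeta_1$ is close to $-\sa^*\omega\se_1\eta$, after a regularization.

\medskip\noindent\textbf{Step 1: Regularization.}
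Let $F$ be obtained from $\se_1\eta$ by restricting $\fp$ and $\fs$ to frequencies at most $N^{1/2}$ in $\R^6$. By Lemma \ref{lem:kernels}, this changes these kernels by $O(N^{-1/5})$ in $L^2$, and the new kernels are $O(N^{3/10})$ in $H^1$. Therefore
\begin{equation}\label{eq:F}
\||V|^{1/2}(\se_1\eta-F)\|\lesssim N^{-1/5},\qquad F=\sqrt{\nu/2}\,\big(u(x)\Upsilon(y)+u(y)\Upsilon(x)\big),
\end{equation}
where $\Upsilon\in L^2(\R^3,\cF)$ has $H^1$ norm $\lesssim N^{3/10}$ with respect to all its variables. By \eqref{eq:phi} and $u\in H^4$,
\begin{equation}\label{eq:omv}
\sup_y\|\omega(\cdot-y)v\|_{L^2}\le CN^{-1}\qquad\text{for }v\in\{u,\nabla u,\nabla^2u\}.
\end{equation}
Write $\omega_{ij}=\omega(x_i-x_j)$ and $\psi_{ij}=\omega_{ij}F_{ij}$. With $\nabla$ the gradient on $\R^{3n}$, we obtain
\begin{equation}\label{eq:omF}
\|\psi_{ij}\|+\|\omega_{ij}\nabla F_{ij}\|\lesssim N^{-1/2}N^{3/10}=N^{-1/5}.
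\end{equation}

\medskip\noindent\textbf{Step 2: The equation for $\psi=\sa^*\omega F$.}
The scattering equation gives
\[
(\cK+V_{ij})\psi_{ij}-V_{ij}F_{ij}=-\dv(\omega_{ij}\nabla F_{ij})-\nabla\omega_{ij}\cdot\nabla F_{ij}.
\]
The first term on the right is $\lesssim N^{-1/5}$ in $H^{-1}$ by \eqref{eq:omF}. Up to exchanging $x$ and $y$, the second is a sum of terms
\[
\sqrt\nu\,(\partial_x\omega)\,v(x)\Upsilon'(y)=\partial_x\big(\sqrt\nu\,\omega\,v(x)\Upsilon'(y)\big)-\sqrt\nu\,\omega\,(\partial v)(x)\Upsilon'(y),
\]
with $v\in\{u,\nabla u\}$ and $\Upsilon'\in\{\Upsilon,\nabla_y\Upsilon\}$. By \eqref{eq:omv} it obeys the same bound.

If $\{l,l'\}\ne\{i,j\}$, we may assume $l\notin\{i,j\}$. Then \eqref{eq:V} in the variable $x_l$ gives
\begin{equation}\label{eq:exch}
\||V_{ll'}|^{1/2}\psi_{ij}\|\le C\|\omega_{ij}\nabla_{x_l}F_{ij}\|\lesssim N^{-1/5}.
\end{equation}
This bounds $V_{ll'}\psi_{ij}$ and $\theta(V_{ll'})_-\psi_{ij}$ in $H^{-1}$.

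For $\beta=1$, the term $\theta(V_{ij})_-\psi_{ij}$ remains. Where $\theta=1$, some particle $l\notin\{i,j\}$ is within $6r$ of another one. Hardy's inequality in $x_l$ gives
\[
\|\theta|V_{ij}|^{1/2}\psi_{ij}\|\lesssim r\sum_{l\ne i,j}\||V_{ij}|^{1/2}\nabla_{x_l}F_{ij}\|\lesssim rN^{3/10}\lesssim N^{-1/5}.
\]
Summing over pairs with \eqref{eq:a}, we have proved
\begin{equation}\label{eq:psi}
\|(\tH+1)\psi-\sa^*VF\|_{H^{-1}}\lesssim N^{-1/5},\qquad\||V|^{1/2}(\sa\psi-\omega F)\|\lesssim N^{-1/5}.
\end{equation}
The second bound follows from \eqref{eq:exch}, since $(\sa\psi-\omega F)_{12}=\sum_{\{i,j\}\ne\{1,2\}}\psi_{ij}$.

\medskip\noindent\textbf{Step 3: Conclusion.}
We have
\[
\zeta_1+\psi=G\big((\tH+1)\psi-\sa^*VF\big)-G\sa^*V\big(\sa\eta+\se_2\eta+\se_1\eta-F\big).
\]
So $\|\zeta_1+\psi\|_{H^1}\lesssim N^{-1/5}$, by \eqref{eq:e}, \eqref{eq:res}, \eqref{eq:F} and \eqref{eq:psi}. Finally,
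\[
\sa\xi+\omega\se_1\xi=\sa\eta+\sa(\zeta-\zeta_1)+\sa(\zeta_1+\psi)-(\sa\psi-\omega F)+\omega(\se_1\eta-F)+\omega\se_1\zeta .
\]
After multiplication by $|V|^{1/2}$, each term is $\lesssim N^{-1/5}$, by the preceding bounds and \eqref{eq:zeta}.\qed

\subsubsection{Clusters of four particles: proof of Lemma \ref{lem:cluster}}

Here $\beta=1$. We use weighted estimates in the manner of Agmon \cite{Agm}, first for three particles and then for four.

\medskip\noindent\textbf{Step 1: A weighted resolvent bound.}
Let $|S|\ge3$, $0<\gamma\le5/4$, $\chi=\rho_S^{-\gamma}$ and $\psi=G\sa^*VF$. Then
\[
\langle\chi\psi,(\tH+1)\chi\psi\rangle=\operatorname{Re}\langle\chi\psi,\chi\sa^*VF\rangle+\big\||\nabla\chi|\psi\big\|^2 .
\]
By Lemma \ref{lem:coer}, the last term is at most $\gamma^2\|\rho_S^{-1}\chi\psi\|^2\le\frac{25}{48}\langle\chi\psi,\tH\chi\psi\rangle$, and it can be absorbed on the left. Using Lemma \ref{lem:coer} again, with \eqref{eq:V} and \eqref{eq:a}, we obtain
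\begin{equation}\label{eq:Agm}
\|\rho_S^{-\gamma-1}G\sa^*VF\|\le C\|\rho_S^{-\gamma}\sa^*VF\|_{H^{-1}}\lesssim\max_{|S'|=|S|}\big\||V_{12}|^{1/2}\rho_{S'}^{-\gamma}F_{12}\big\|.
\end{equation}

We apply this to $F=\sa\eta$ and to $F=\se\psi$ with $\psi\in\{\eta,\zeta_1,\dots,\zeta_4\}$. All these $\psi$ satisfy $\|\psi\|_{H^1}\lesssim1$. Expanding $d_x$ and $d_y$, we write $F_{12}$ as a sum of $\lesssim1$ terms, with $(x,y)=(x_1,x_2)$. In a given term, a variable other than $x,y$ is of one of two kinds. It is \emph{created} if it occurs as $z$ in a factor $\fs(x,z)$, or as $z'$ in a factor $\fs(y,z')$. Otherwise it is a \emph{spectator}, that is, an argument of $\psi$ on which the operator does not act. All variables of $\sa\eta$ other than $x,y$ are spectators. We will use two facts.
\begin{itemize}
\item[(a)] The bounds \eqref{eq:e} hold term by term, and a derivative in a spectator falls on $\psi$. Suppose that $S$ contains a spectator. By Hardy's inequality in that variable, the norm of the term with the weight $|V_{12}|^{1/2}\rho_S^{-1}$ is $\lesssim1$ for $\se_1\psi$, and $\lesssim N^{-1/4}$ for $\se_2\psi$ and $\sa\eta$.
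\item[(b)] By Lemma \ref{lem:kernels} and the fractional Hardy inequality, $\||x-z|^{-2/5}\fs(x,z)\|_{L^2(\dd z)}\le Cm(x)$.
\end{itemize}

\medskip\noindent\textbf{Step 2: Three particles.}
Let $|S|=3$ and $\gamma=1/4$. If $S$ contains a spectator, we use $\rho_S^{-1/4}\le1+\rho_S^{-1}$ and (a). If not, $S$ consists of three of the variables $x,y,z,z'$, so it contains $\{x,z\}$ or $\{y,z'\}$. In the first case we use $\rho_S^{-1/4}\le1+C|x-z|^{-2/5}$ and (b), and the second case is symmetric. Thus the right side of \eqref{eq:Agm} is $\lesssim1$, and
\begin{equation}\label{eq:three}
\|\rho_S^{-5/4}\psi\|\lesssim1\qquad\text{for }|S|=3\text{ and }\psi\in\{\eta,\zeta_1,\dots,\zeta_5\}.
\end{equation}
For $\eta$ itself, this follows from $\||x|^{-5/4}v\|_{L^2(\R^3)}\le C\|v\|_{H^2}$.

\medskip\noindent\textbf{Step 3: Four particles.}
Let $|S|=4$ and $\gamma=5/4$. We claim that the right side of \eqref{eq:Agm} is again $\lesssim1$.

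Consider first $\sa\eta$ and the terms of $\se_2\psi$. If $S$ contains a spectator, then $\rho_S^{-5/4}\le r^{-1/4}\rho_S^{-1}$ and (a) give the bound $(rN)^{-1/4}\le1$. If not, the term contains $\fs(x,z)\fs(y,z')$ and $S=\{x,y,z,z'\}$. Then
\[
\rho_S^{-5/4}\le Cr^{-9/20}|x-z|^{-2/5}|y-z'|^{-2/5},
\]
and (b) with \eqref{eq:Vm} gives the bound $r^{-9/20}N^{-1/2}\le1$.

Consider now $\se_1\psi$, where by symmetry we may assume that the prefactor is $u(x)$. The term $\sqrt\nu\,u(x)a_y\psi$ contains $\psi$ evaluated at all variables except $x$. We bound $\rho_S$ from below by $\rho_{S'}$, where $S'\subset S$ has three elements and does not contain $x$. We then integrate in $x$ with \eqref{eq:Vm} and use \eqref{eq:three}.

In a term of $\sqrt\nu\,u(x)d_y\psi$, at most three variables are not spectators. If $S$ contains three spectators, we use \eqref{eq:three} again. Otherwise $S$ contains a spectator $x_l$ and a variable $x_{l'}$ which is not a spectator, and we use $\rho_S\ge|x_l-x_{l'}|/\sqrt2$. For the parts of $d_y$ involving $\fs$ and $\fp$, the variables that are not spectators are integrated against the densities
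\[
\nu|V(x-y)|\,|u(x)|^2|\fs(y,z')|^2\qquad\text{and}\qquad\nu|V(x-y)|\,|u(x)|^2m(y)^2,
\]
respectively; for $\fp$ we have applied the Cauchy-Schwarz inequality to the annihilated variable. By \eqref{eq:Vm} and the symmetry of $\fs$, every one-variable marginal of these densities is $\lesssim m^2$. Since
\[
\sup_{x_l}\int m(x_{l'})^2|x_{l'}-x_l|^{-5/2}\dd x_{l'}\le C,
\]
these terms are $\lesssim\|\psi\|\lesssim1$. This proves the claim.

We conclude that $\|\rho_S^{-9/4}\zeta\|\lesssim1$ whenever $|S|=4$. Since $0\le\cZ\le Cn^2N^2\sum_{|S|=4}\one(\rho_S\le Cr)$, we obtain $\|\cZ\zeta\|\lesssim N^2r^{9/4}\lesssim N^{-1/4}$.\qed

\subsection{Norm approximation}

It remains to return to a fixed number of particles. We identify $\cF$ with $\cF(\mathbb Cu)\otimes\cF_+(t)$ and denote by $(e_l)_{l\ge0}$ the occupation number basis of the first factor. Let
\[
c_l=\langle e_l,\mathcal We_0\rangle=e^{-\nu/2}\nu^{l/2}/\sqrt{l!}\,,\qquad\Pi=c_N^{-1}\,U_N\one(\cN=N)\,\mathcal W .
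\]
By Stirling's formula, $c_N^{-1}\le CN^{1/4}$. We compare $\Pi$ with the map $\pi$ defined, for $\Phi\in\cF_+(t)$, by $\pi(e_l\otimes\Phi)=\tau_l\Phi$, where
\[
\tau_0=1,\qquad\tau_1=0,\qquad\sqrt{l+1}\,\tau_{l+1}+\sqrt l\,\tau_{l-1}=0 .
\]
Then $|\tau_l|\le1$ and $\pi(a(u)+a^*(u))=0$. The Cauchy-Schwarz inequality in $l$ gives
\[
\|(\cN+1)^j\pi\xi\|\le C\|(\cN+1)^{j+1}\xi\|.
\]

\begin{lem}\label{lem:proj}
We have
\[
\|\Pi\xi\|\le C\|(\cN+1)\xi\|,\qquad\|(\Pi-\pi)\xi\|\le CN^{-1/2}\|(\cN+1)^3\xi\|.
\]
If $i\partial_t\Xi=\mathbb L\Xi$ and $\Xi$ has finite moments of $\cN$, then $\pi\Xi$ solves $i\partial_t\Phi=\mathbb H\Phi$, up to a phase which does not depend on $\Xi$.
\end{lem}

\begin{proof}
On the range of $\one(\cN+1>N^{1/4})$, both estimates follow from $\|\Pi\|\le CN^{1/4}$ and the bound on $\pi$.

If $\Phi\in\cF_+$ has $n\le N$ particles, then $\Pi(e_l\otimes\Phi)=\tau_{l,n}\Phi$ with $\tau_{l,n}=c_N^{-1}\langle e_{N-n},\mathcal We_l\rangle$. The identity $\mathcal W^*\cN\mathcal W=\cN+\sqrt\nu(a(u)+a^*(u))+\nu$ gives
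\[
\sqrt{l+1}\,\tau_{l+1,n}+\sqrt l\,\tau_{l-1,n}=\nu^{-1/2}(1-l-n)\tau_{l,n}.
\]
Let $L=l+n+1\le N^{1/4}$. We have $\tau_{0,n}=c_{N-n}/c_N=1+O(n^2/N)$. Induction on $l$ gives first $|\tau_{l,n}|\le C(1+L\nu^{-1/2})^L\le C$, and then $|\tau_{l,n}-\tau_l|\le CL^2N^{-1/2}$. Both estimates follow by the Cauchy-Schwarz inequality in $l$.

For the last statement, note that
\[
\mathbb L=\dG(h)+\frac12\iint\tw(x-y)\,{:}\varrho_x\varrho_y{:}\,\dd x\,\dd y,\qquad\varrho_x=u(x)a_x^*+\overline{u(x)}a_x .
\]
Write $\varrho_x=\varrho_x^++|u(x)|^2X$, where $X=a(u)+a^*(u)$ and $\varrho_x^+$ acts on $\cF_+$. Keeping only $\varrho^+$ in the formula for $\mathbb L$ gives $\mathbb H$. With $\mu=\frac12\int(\tw*|u|^2)|u|^2$, we find
\[
\mathbb L=\mathbb H+X\Big(\int(\tw*|u|^2)(x)\varrho_x^+\,\dd x+\mu X\Big)-\mu .
\]
Hence $\pi\mathbb L=\pi(\mathbb H-\mu)$. The one-body flow of $h(t)$ maps $u_0$ to $u(t)$. In the interaction picture with respect to $\dG(h)$, the map $\pi$ is therefore independent of time. It commutes with $\mathbb H-\dG(h)$, which acts only on the factor $\cF_+$. So $i\partial_t(\pi\Xi)=(\mathbb H-\mu)\pi\Xi$.
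\end{proof}

\subsection{Proof of Theorem \ref{theo}}

\subsubsection*{Proof of (1)}
Assumption \eqref{eq:init} says that $\langle\Phi(0),\mathcal M\Phi(0)\rangle\le1+C_0$. Let $n_0=\Lambda^{\sigma/5}$, and let $\Phi'(t)$ solve the Bogoliubov equation with $\Phi'(0)=\one(\cN\le n_0)\Phi(0)$. By unitarity,
\begin{equation}\label{eq:cut}
\|\Phi(t)-\Phi'(t)\|\le Cn_0^{-1/2}=C\Lambda^{-\sigma/10}.
\end{equation}
Let $\eta'$ solve $i\partial_t\eta'=(\cK+\bB)\eta'$ with $\eta'(0)=e^{-B(0)}\Phi'(0)$. Proposition \ref{prop:Bog} gives $\|\eta'(t)\|_j\le C_jn_0^j$. Up to a phase, $e^B\eta'$ evolves under $\mathbb L$. Since $\pi$ is the identity on $\cF_+$, Lemma \ref{lem:proj} shows that
\[
\pi e^B\eta'(t)=e^{i\vartheta'(t)}\Phi'(t),
\]
where the phase is independent of the initial data and $\vartheta'(0)=0$.

Set $\eta=P\eta'$. It satisfies the hypotheses of Proposition \ref{prop:corr}, and
\[
(i\partial_t-\cK-\bB)\eta=\bB(1-P)\eta'-(1-P)\bB\eta' .
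\]
Since $\mathcal M\ge\dG(1-\Delta)^\sigma$, we have $\|(\cN+1)^j(1-P)\,\cdot\,\|\le\Lambda^{-\sigma/2}\|\cdot\|_j$. With Proposition \ref{prop:Bog} this gives
\[
\|(\cN+1)(\eta-\eta')\|+\|(\cN+1)(i\partial_t-\cK-\bB)\eta\|\le C\Lambda^{-\sigma/2}n_0^2=C\Lambda^{-\sigma/10}.
\]
Let $\xi=\eta+\zeta$, with $\zeta$ given by Proposition \ref{prop:corr}. The vector $\zeta$ and the remainder in that proposition have at most $2\Lambda$ particles. We now fix $\varepsilon_0$ so small that all the errors of the form $\Lambda^cN^{-1/5}$ are at most $\Lambda^{-2}$. Then
\begin{equation}\label{eq:final}
\|(\cN+1)(\xi-\eta')\|+\|(\cN+1)(i\partial_t-\cG)\xi\|\le C\Lambda^{-\sigma/10}.
\end{equation}

Our approximate solution is
\[
\Psi^{\rm app}=c_N^{-1}\one(\cN=N)\,\mathcal U\xi,\qquad\text{that is,}\qquad U_N\Psi^{\rm app}=e^{i\vartheta}\Pi e^B\xi .
\]
Since $\mathcal H$ commutes with $\cN$, Lemmas \ref{lem:gen} and \ref{lem:proj}, Proposition \ref{prop:Bog} and \eqref{eq:final} give
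\[
\|(i\partial_t-H_N)\Psi^{\rm app}\|=\|\Pi e^B(i\partial_t-\cG)\xi\|\le C\Lambda^{-\sigma/10}.
\]
With $\vartheta_N=\vartheta+\vartheta'$, they also give
\[
\|U_N\Psi^{\rm app}-e^{i\vartheta_N}\Phi'\|\le\|\Pi e^B(\xi-\eta')\|+\|(\Pi-\pi)e^B\eta'\|\le C\Lambda^{-\sigma/10}+CN^{-1/2}n_0^3\le C\Lambda^{-\sigma/10}.
\]
At $t=0$, this and \eqref{eq:cut} show that $\|\Psi^{\rm app}(0)-\Psi_N(0)\|\le C\Lambda^{-\sigma/10}$. By Duhamel's formula, the same bound holds on $[0,T]$. Combining these estimates with \eqref{eq:cut} proves (1), with $\alpha=\varepsilon\sigma/10$.

\subsubsection*{Proof of (2)}
We have $\|(\cN+1)\Phi'\|\le C\|(\cN+1)^2\eta'\|\le Cn_0^2$. The vector $U_N\Psi_N$ has at most $N$ particles, so
\[
\big(1-\langle u,\Gamma^{(1)}_{\Psi_N}u\rangle\big)^{1/2}=\|(\cN/N)^{1/2}U_N\Psi_N\|\le\|U_N\Psi_N-e^{i\vartheta_N}\Phi'\|+CN^{-1/2}n_0^2\le CN^{-\alpha}.
\]
The trace norm of $\Gamma^{(1)}_{\Psi_N}-|u\rangle\langle u|$ is at most twice the left side. The convergence to $|\varphi\rangle\langle\varphi|$ follows from Proposition \ref{prop:GP}.

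\subsubsection*{Proof of (3)}
We repeat the argument with $\omega=0$, $f=1$, $\tw=w_N$ and $\varepsilon=\varepsilon_0(1-2\beta)$. The scattering equation was used in only two places.

The first is the bound on $\tilde k$ in Lemma \ref{lem:kernels}. Now $\tilde k=k$, and
\[
\||V|^{1/2}k\|\le C\lambda^{1/2}\|K_2\|_{H^{-1}}\le C\lambda^{1/2}\|w_N\|_{L^{6/5}}\le CN^{\beta-1/2}.
\]
The same holds for $\partial_tk$. So the second bound in \eqref{eq:e} holds with $N^{\beta-1/2}$ in place of $N^{-1/4}$.

The second is Lemma \ref{lem:short}. It is replaced by
\[
\||V|^{1/2}\sa\xi\|\lesssim\lambda^{1/2}\|\xi\|_{H^1}\lesssim N^{\beta-1/2},
\]
which follows from \eqref{eq:V} and \eqref{eq:zeta}. Proposition \ref{prop:corr} thus holds with $N^{\beta-1/2}$ in place of $N^{-1/5}$, and the rest of the proof is unchanged.\qed

\end{document}
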